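\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diag}{\operatorname{diag}}

\title{A periodicity criterion for T-systems and Y-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The restricted T-systems of quantum affine algebras belong to a large class of recurrences $T_a(u)T_a(u+p_a)=M^+_a(u)+M^-_a(u)$ which are exchange relations in cluster algebras. Each member of the class is encoded by two polynomial matrices $A_\pm(z)$. We prove that such a T-system is periodic if and only if $\det A_+(z)\det A_-(z)$ has no positive real zero, and we determine its minimal period. For systems invariant under time reversal, we show that it suffices to test $z=1$. In that case we also prove half-periodicity, with half-period $h_++h_-$, where $e^{\pi i/h_\pm}$ is the first zero of $\det A_\pm(z)$ on the unit circle. The same periodicities hold for the Y-systems. The proofs use no classification.
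\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Zamolodchikov \cite{Z} predicted that the Y-systems attached to simply laced Dynkin diagrams are periodic. Inoue, Iyama, Kuniba, Nakanishi and Suzuki \cite{IIKNS} formulated the corresponding statement for the level $\ell$ restricted T-system of any finite type $X_r$: a shift of the spectral parameter by $h^\vee+\ell$ permutes the variables by an involution. They proved it for the simply laced types, for $C_r$, and for $B_r$ at level $2$. The other cases were settled in \cite{IIKKN}, and further periodic families were found in \cite{NS,GP,C1}.

All these systems are sequences of exchange relations in cluster algebras \cite{N1}. Mizuno \cite{M1} characterized the recurrences of this kind by pairs of polynomial matrices $A_\pm(z)$, called \emph{T-data}. He also found a necessary condition for periodicity, the \emph{simultaneous positivity} of $A_+(1)$ and $A_-(1)$. Sufficient conditions of this kind have been obtained only for special classes, by listing the candidates and treating them one by one. To determine the periodic systems is stated as an open problem in \cite[\S1.1]{M2}.

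In this paper we give a necessary and sufficient condition for all systems whose left hand side is $T_a(u)T_a(u+p_a)$. There are two main results.

\begin{itemize}
\item[(1)] The system is periodic if and only if neither $\det A_+(z)$ nor $\det A_-(z)$ has a positive real zero. The minimal period can be read off from a constant solution (Theorem \ref{thm:A}).
\item[(2)] Suppose that the system is invariant under time reversal, as the restricted T-systems are. Then simultaneous positivity is sufficient. The system has two ``Coxeter numbers'' $h_\pm$, defined by $\det A_\pm(z)$, and it is half-periodic with half-period $h_++h_-$ (Theorem \ref{thm:B}).
\end{itemize}

The paper has three parts. In the first (Sections \ref{sec:data} and \ref{sec:results}) we fix the setting, state the theorems and compare them with earlier work. In the second (Sections \ref{sec:newton} and \ref{sec:PF}) we prove them by two different methods. In the third (Sections \ref{sec:ex} and \ref{sec:open}) we recover the number $h^\vee+\ell$, give a further example, and say what remains open.

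\section{T-data and their T and Y-systems}\label{sec:data}

We write $[c]_+=\max(c,0)$, $\rho(M)$ for the spectral radius of a matrix $M$, and $\one$ for the vector with all entries $1$. Inequalities between vectors or matrices are entrywise.

\subsection{T-data}

Let $I$ be a nonempty finite set and let $p_a$ ($a\in I$) be positive integers. Let $n^\pm_{ab;k}$ ($a,b\in I$, $k\in\Z$) be nonnegative integers which vanish unless $0<k<p_a$ and satisfy $n^+_{ab;k}n^-_{ab;k}=0$. Put
\[
N_0(z)=\diag(1+z^{p_a}),\quad N_\pm(z)=\Bigl(\sum_k n^\pm_{ab;k}z^k\Bigr)_{a,b\in I},\quad A_\pm=N_0-N_\pm .
\]

\begin{defn}[\cite{M1}]
Let $D=\diag(d_a)$ with positive integers $d_a$. The triple $\alpha=(A_+,A_-,D)$ is a \emph{T-datum} if the numbers $\check n^\pm_{ab;k}=d_a^{-1}n^\pm_{ab;k}d_b$ are integers and
\begin{equation}\label{eq:symp}
A_+(z)\,D\,A_-(z^{-1})^\tr=A_-(z)\,D\,A_+(z^{-1})^\tr .
\end{equation}
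\end{defn}

In \cite{M1} a nondiagonal $N_0$ is also allowed. \emph{In this paper $N_0$ is always diagonal.} For $D=1$ this is the class studied in \cite{M2}.

An element $x=(b,u)$ of $I\times\Z$ is called a \emph{label}, and $u$ is its \emph{time}. We put $x^\pm=(b,u\pm p_b)$, and $n^\pm(w,x)=n^\pm_{ab;k}$ for $w=(a,u+k)$.

\begin{defn}
The \emph{T-system} of $\alpha$ is the family of relations
\begin{equation}\label{eq:T}
T_xT_{x^+}=\prod_w T_w^{\,n^+(w,x)}+\prod_w T_w^{\,n^-(w,x)}\qquad(x\in I\times\Z).
\end{equation}
The \emph{Y-system} of $\alpha$, for elements $Y_x$ of a semifield, is
\begin{equation}\label{eq:Y}
Y_{(a,u)}Y_{(a,u-p_a)}=\prod_{b,k}\frac{(1\oplus Y_{(b,u-k)})^{\check n^-_{ab;k}}}{(1\oplus Y_{(b,u-k)}^{-1})^{\check n^+_{ab;k}}}.
\end{equation}
\end{defn}

For $s\in\Z$ let $\Sigma_s=\{(a,u)\mid s\le u<s+p_a\}$. If $x$ has time $s$ and $n^\pm(w,x)\ne0$, then $w\in\Sigma_s\cap\Sigma_{s+1}$. We regard each $T_x$ as a rational function of the independent variables $T_w$ ($w\in\Sigma_0$). The \emph{T-algebra}, with generators $T_x^{\pm1}$ and relations \eqref{eq:T}, is a localization of the Laurent polynomial ring in these variables. Hence an identity among the rational functions $T_x$ holds for every solution by units of a commutative ring.

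We call $\Omega>0$ a \emph{period} if $T_{(a,u+\Omega)}=T_{(a,u)}$ for all $a,u$. The T-system is \emph{periodic} if it has a period.

\subsection{Facts from cluster algebras}

We use the following four known results. A vector is \emph{sign-coherent} if it is $\ge0$ or $\le0$.

\smallskip
(C1) \emph{Realization} \cite[\S3]{M1}. There are seeds $\mathcal S_s=((T_x)_{x\in\Sigma_s},B^s)$, $s\in\Z$, of a skew-symmetrizable cluster algebra without coefficients, such that
\[
B^s_{wx}=n^+(w,x)-n^-(w,x)\qquad\text{for $x$ of time $s$}.
\]
The seed $\mathcal S_{s+1}$ is obtained from $\mathcal S_s$ by the commuting mutations at all labels $x$ of time $s$, with $x$ renamed $x^+$. The matrices $B^s$ are invariant under shift of time.

\smallskip
(C2) \emph{Positivity} \cite{LS,GHKK}. Every cluster variable is a Laurent polynomial in every cluster, with nonnegative integer coefficients.

\smallskip
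(C3) \emph{$g$-vectors} \cite{FZ2,NZ,GHKK}. Fix a reference seed with matrix $(b_{jk})$.
\begin{itemize}
\item[(i)] When the reference seed is mutated at $k$, a $g$-vector changes by $g_k'=-g_k$ and $g'_j=g_j+[b_{jk}]_+[g_k]_+-[-b_{jk}]_+[-g_k]_+$ for $j\neq k$.
\item[(ii)] The matrix $G$ whose columns are the $g$-vectors of a cluster is invertible over $\Z$. All rows of $G$ and of $G^{-1}$ are sign-coherent.
\item[(iii)] In an exchange relation $XX'=M^++M^-$, the $g$-vector of $XX'$ equals that of $M^+$ or that of $M^-$.
\end{itemize}

\smallskip
(C4) \emph{Synchronicity} (\cite[Theorems 5.2, 5.5]{N2} with \cite[Theorem 3.19]{M1}). Let $L\in\Z$, and let $\omega$ be a permutation of $I$ with $p_{\omega(a)}=p_a$. Suppose that $T_{(\omega(a),k+L)}$ has the $g$-vector $e_{(a,k)}$ with respect to $\mathcal S_0$ for all $(a,k)\in\Sigma_0$. Then $T_{(\omega(a),u+L)}=T_{(a,u)}$ for all $a,u$. This last identity in turn implies $Y_{(\omega(a),u+L)}=Y_{(a,u)}$ for every solution of \eqref{eq:Y} in every semifield.

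\section{Periodicities of T and Y-systems}\label{sec:results}

\subsection{Periodicity criterion}

A \emph{constant solution} is a solution of \eqref{eq:T} in positive real numbers which does not depend on time.

\begin{thm}\label{thm:A}
Let $\alpha$ be a T-datum.

(1) Criterion: The T-system of $\alpha$ is periodic if and only if the polynomial $\det A_+(z)\det A_-(z)$ has no positive real zero.

(2) Minimal period: In this case a constant solution exists. Let $M_b^\pm$ be the values at this solution of the two monomials in \eqref{eq:T} for $x=(b,0)$, and put $F=\diag\bigl(M_b^+/(M_b^++M_b^-)\bigr)$. Then all zeros of
\[
\chi(z)=\det\bigl(A_+(z)F+A_-(z)(1-F)\bigr)
\]
are roots of unity, and the minimal period is the least common multiple of their orders.
\end{thm}

By (C4), every period of the T-system is also a period of the Y-system.

\subsection{Half-periodicity}

\begin{defn}
A T-datum is \emph{reversible} if $n^\pm_{ab;k}=n^\pm_{ab;p_a-k}$ for all $a,b,k$. It is \emph{irreducible} if the nonnegative matrix $N_+(1)+N_-(1)$ is irreducible, that is, if no nonempty proper subset $W\subset I$ has $n^\pm_{ab;k}=0$ for all $a\notin W$, $b\in W$ and all $k$.
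\end{defn}

Reversibility is modelled on the Cartan-like T-data of \cite{M1}. It implies that $T_{(a,u)}\mapsto T_{(a,p_a-u)}$ preserves \eqref{eq:T}.

\begin{rem}
Every T-datum is a direct sum of irreducible ones. Indeed, let $W$ be as in the definition, and let $w\in W\times\Z$. When $w$ enters the cluster, its row of $B^s$ vanishes outside $W\times\Z$, by (C1) and skew-symmetrizability. A later mutation at $x'$ changes an entry $B_{wx}$ with $x\ne x'$ only if $B_{wx'}B_{x'x}\neq0$. For $x\notin W\times\Z$ the second factor vanishes if $x'\in W\times\Z$, and otherwise the first vanishes by induction. So $n^\pm(w,x)=0$ for all $x\notin W\times\Z$, and the datum splits.
\end{rem}

\begin{thm}\label{thm:B}
Let $\alpha$ be reversible and irreducible. Its T-system is periodic if and only if
\begin{equation}\label{eq:rho}
\rho(N_+(1))<2\quad\text{and}\quad\rho(N_-(1))<2 .
\end{equation}
In this case there is a smallest $\theta_\pm>0$ with $\det A_\pm(e^{i\theta_\pm})=0$, and $h_\pm=\pi/\theta_\pm$ are integers. Moreover, the following hold for some permutation $\omega$ of $I$ with $\omega^2=\mathrm{id}$.

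(1) Half-periodicity: $T_{(a,u+h_++h_-)}=T_{(\omega(a),u)}$.

(2) Periodicity: $T_{(a,u+2(h_++h_-))}=T_{(a,u)}$.

(3) Reddening: The $G$-matrices of $\mathcal S_{h_-}$ and $\mathcal S_{-h_+}$ with respect to $\mathcal S_0$ are negatives of permutation matrices.

The identities (1) and (2) also hold for every solution of the Y-system.
\end{thm}

\subsection{Known and related results}

(i) The restricted T and Y-systems and the systems of pairs of Dynkin diagrams are known to be periodic \cite{FZ1,K1,IIKNS,IIKKN}. Geometric proofs for the restricted systems are given in \cite{SW,M4}. The sine-Gordon systems are treated in \cite{NS}.

(ii) For bipartite recurrent quivers, where all $p_a$ equal $2$, Galashin and Pylyavskyy \cite{GP} showed that periodicity is equivalent to the existence of a strictly subadditive labeling, and to the existence of a constant solution with values greater than $1$. Chin classified the periodic skew-symmetrizable systems of this form \cite{C1} and proved their half-periodicity \cite{C2}. These proofs of periodicity go through classifications. Every datum with all $p_a=2$ is reversible.

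(iii) Mizuno \cite[\S5]{M1} proved that a periodic T-datum admits $v>0$ with $A_\pm(1)^\tr v>0$. By Lemma \ref{lem:v} this is equivalent to \eqref{eq:rho}, so Theorem \ref{thm:B} proves the converse for reversible data. In \cite{M2} he classified the periodic data with $|I|=2$ and $D=1$. He expected that periodic data of any size have reddening sequences in both time directions \cite[\S1.4, (P1)]{M2}. Theorem \ref{thm:B}(3) confirms this for reversible data and gives the lengths.

(iv) The polynomial $\chi(z)$ is the analogue for T-systems of the characteristic polynomial studied in \cite{M3}.

\subsection{Summary of methods}

\emph{1. Newton polytope method} (Section \ref{sec:newton}). We evaluate $T_x$ at a constant solution. Positivity in the clusters adjacent to the initial one then bounds a vertex of the Newton polytope of $T_x$, uniformly in $x$. Constant solutions were used in \cite{GP}, and Laurent positivity was used in \cite{Ish} to find fixed points of finite groups of cluster transformations. Here we go from the fixed point to finiteness.

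\emph{2. Perron--Frobenius method} (Section \ref{sec:PF}). A nonnegative null vector of $A_\pm(e^{i\theta_\pm})$ gives a sine wave which solves the $g$-vector recursion for half a wavelength. This forces one $g$-vector to become negative, and the exchange relations pass the property on to all the others. The null vector is the mass vector of the thermodynamic Bethe ansatz \cite{Z}, and the wave recalls the rotating central charges of \cite{CNV}. That two reddening sequences give periodicity is known \cite{IIKKN,K2}, \cite[Proposition 2.7]{M2}.

\section{Newton polytope method: arbitrary T-data}\label{sec:newton}

In this section we prove Theorem \ref{thm:A}. For $\lambda>0$ put
\[
R_\pm(\lambda)=N_0(\lambda)^{-1}N_\pm(\lambda)\ge0 .
\]
Since $0<k<p_a$ in row $a$, these matrices tend to $0$ as $\lambda\to0$ and as $\lambda\to\infty$. Continuity and the Perron--Frobenius theorem give the following alternative for each sign $\e$. Either
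\begin{equation}\label{eq:good}
\rho(R_\e(\lambda))<1\quad\text{for all }\lambda>0,
\end{equation}
and $\det A_\e$ has no positive zero; or $A_\e(\lambda)\mu=0$ for some $\lambda>0$ and some nonzero $\mu\ge0$. Note that \eqref{eq:good} at $\lambda=1$ says $\rho(N_\e(1))<2$.

\subsection{Necessity}

Suppose that $\Omega$ is a period and that $A_\e(\lambda)\mu=0$ as above.

Let $\lambda=1$. Following \cite{M1}, take any positive solution and put $v_a=\sum_{u=1}^{\Omega}\log T_{(a,u)}$. The left hand side of \eqref{eq:T} exceeds each monomial on the right, so $v^\tr A_\e(1)>0$. This contradicts $A_\e(1)\mu=0$.

Let $\lambda\ne1$. In the semifield $(\R,+,\max)$, the system \eqref{eq:Y} reads
\[
y_{(a,u)}+y_{(a,u-p_a)}=\sum_{b,k}\bigl(\check n^-_{ab;k}[y_{(b,u-k)}]_+-\check n^+_{ab;k}[-y_{(b,u-k)}]_+\bigr).
\]
It is solved by $y_{(a,u)}=-\e\,d_a^{-1}\mu_a\lambda^{-u}$, which is not periodic. This contradicts (C4). Hence periodicity implies \eqref{eq:good} for both signs.

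\subsection{Constant solution}

\begin{lem}\label{lem:v}
Condition \eqref{eq:rho} holds if and only if there is $v>0$ with $A_+(1)^\tr v>0$ and $A_-(1)^\tr v>0$. In this case there is a constant solution $T_{(a,u)}=e^{\xi_a}$ with all $\xi_a>0$.
\end{lem}

\begin{proof}
We omit the argument $z=1$, so that $A_\pm=2-N_\pm$. If $v$ exists, then $N_\pm^\tr v<2v$, which gives \eqref{eq:rho}.

Conversely, assume \eqref{eq:rho}. Then $A_\pm^{-1}=\sum_{j\ge0}2^{-j-1}N_\pm^j$ is nonnegative with positive diagonal. By \eqref{eq:symp} we may define
\[
v=(A_+DA_-^\tr)^{-1}\one=(A_-DA_+^\tr)^{-1}\one .
\]
Then $v>0$ and $A_\pm^\tr v=D^{-1}A_\mp^{-1}\one>0$.

Consider the map
\[
\xi\longmapsto\Bigl(\tfrac12\log\bigl(e^{(N_+^\tr\xi)_b}+e^{(N_-^\tr\xi)_b}\bigr)\Bigr)_{b\in I}.
\]
For large $\Lambda$ it sends the box $0\le\xi\le\Lambda v$ into itself, because $N_\pm^\tr v<2v$. By Brouwer's theorem it has a fixed point there. This is a constant solution with $\xi_b\ge\frac12\log2$.
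\end{proof}

\subsection{Two estimates}

The first estimate holds in any cluster algebra.

\begin{lem}\label{lem:slack}
Let $(X_i)$ be a cluster and let $q=(q_i)$ be a point with positive coordinates. There is $\kappa>0$ with the following property. If $Z$ is a cluster variable and $X^\nu$ occurs in its Laurent expansion, then
\[
\log Z(q)\ \ge\ \sum_j\nu_j\log q_j+\kappa\,[-\nu_i]_+\qquad\text{for every }i .
\]
\end{lem}

\begin{proof}
Let $X_iX_i'=E_i=E_i^++E_i^-$ be the exchange relation at $i$, and put
\[
\kappa=\min_i\log\frac{E_i(q)}{\max(E_i^+(q),E_i^-(q))}>0 .
\]
For $\nu_i\ge0$ the claim is $Z(q)\ge q^\nu$, which follows from (C2).

Let $\nu_i=-d<0$. Write $Z=\sum_jX_i^jZ_j$, where $Z_j$ does not involve $X_i$. In the cluster mutated at $i$, the coefficient of $(X_i')^d$ in $Z$ is $Q=E_i^{-d}Z_{-d}$. By (C2), $Q$ is a Laurent polynomial with nonnegative integer coefficients. As $X^\nu$ occurs in $X_i^{-d}E_i^dQ$, we have
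\[
X^\nu=X_i^{-d}(E_i^+)^j(E_i^-)^{d-j}X^{\nu'}
\]
for some $0\le j\le d$ and some monomial $X^{\nu'}$ of $Q$. Therefore
\[
Z(q)\ge q_i^{-d}E_i(q)^dq^{\nu'}\ge q^\nu e^{\kappa d}.\qedhere
\]
\end{proof}

The second estimate is linear.

\begin{lem}\label{lem:bound}
Assume \eqref{eq:good} for $\e=+$. Let $\sigma_x\ge0$ $(x\in I\times\Z)$ and $C\ge0$ satisfy
\begin{equation}\label{eq:sub}
\sigma_x+\sigma_{x^+}\le\sum_wn^+(w,x)\sigma_w+C\qquad\text{for all }x .
\end{equation}
Then the family $(\sigma_x)$ is bounded.
\end{lem}

\begin{proof}
Put $K_s=\max_{x\in\Sigma_s}\sigma_x$. By \eqref{eq:sub}, $K_{s\pm1}$ is at most a constant times $K_s+1$. So $\sigma$ grows at most exponentially in both time directions.

Let $\phi(\lambda)=(1-R_+(\lambda))^{-1}\one\ge\one$. This vector is continuous in $\lambda$ and tends to $\one$ as $\lambda\to0$ or $\infty$. Hence it is bounded and uniformly continuous as a function of $\log\lambda$. For $\delta>0$ define
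\[
\beta_{(a,u)}=e^{-\delta u^2}\phi_a(e^{2\delta u}),\qquad
\beta'_w=\beta_w+\beta_{w^-}-\sum_xn^+(w,x)\beta_x .
\]
Put $\lambda=e^{2\delta u}$. For each fixed $k$ we have
\[
\beta_{(b,u-k)}=e^{-\delta u^2}\lambda^k\bigl(\phi_b(\lambda)+o(1)\bigr)\qquad(\delta\to0),
\]
uniformly in $u$. Since $\lambda^k\le1+\lambda^{p_a}$ for $0\le k\le p_a$, it follows that
\begin{align*}
\beta'_{(a,u)}&=e^{-\delta u^2}(1+\lambda^{p_a})\bigl(\phi_a(\lambda)-(R_+(\lambda)\phi(\lambda))_a+o(1)\bigr)\\
&=e^{-\delta u^2}(1+\lambda^{p_a})(1+o(1)),
\end{align*}
again uniformly in $u$. Fix $\delta$ so small that all $\beta'_w$ are positive.

Multiply \eqref{eq:sub} by $\beta_x$ and sum over $x$. The sums converge absolutely, and we obtain $\sum_w\sigma_w\beta'_w\le C\sum_x\beta_x$. In particular
\[
\sigma_{(a,0)}\le C\sum_x\beta_x\big/\beta'_{(a,0)} .
\]
The hypothesis is invariant under shift of time, so the same bound holds for every $\sigma_{(a,u)}$.
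\end{proof}

\subsection{Sufficiency}

Assume \eqref{eq:good} for both signs, and take $\xi$ from Lemma \ref{lem:v}. Put $\xi_x=\xi_a$ for $x=(a,u)$. Let $q=(e^{\xi_w})_{w\in\Sigma_0}$, so that
\begin{equation}\label{eq:value}
T_x(q)=e^{\xi_x}\qquad\text{for all }x .
\end{equation}
For $\nu\in\Z^{\Sigma_0}$ write $\nu\cdot\xi=\sum_{w\in\Sigma_0}\nu_w\xi_w$. Order $\Z^{\Sigma_0}$ totally, first by $\nu\cdot\xi$ and then lexicographically. This order is compatible with addition.

Let $\nu(x)$ be the largest exponent in the Laurent expansion of $T_x$. By (C2) there is no cancellation in \eqref{eq:T}, so
\begin{equation}\label{eq:lead}
\nu(x)+\nu(x^+)=\max\Bigl(\sum_wn^+(w,x)\nu(w),\ \sum_wn^-(w,x)\nu(w)\Bigr).
\end{equation}

\emph{Step 1. The vectors $\nu(x)$ lie in a finite set.} Put $\sigma_x=\xi_x-\nu(x)\cdot\xi$. Lemma \ref{lem:slack} and \eqref{eq:value} give
\begin{equation}\label{eq:key}
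\sigma_x\ge\kappa\,[-\nu(x)_w]_+\ge0\qquad(w\in\Sigma_0).
\end{equation}
By \eqref{eq:lead}, the numbers $\sigma_x$ satisfy \eqref{eq:sub} with $C=2\max_a\xi_a$. So they are bounded, by Lemma \ref{lem:bound}. Now \eqref{eq:key} bounds the entries of $\nu(x)$ from below. They are then also bounded from above, because $\nu(x)\cdot\xi\le\xi_x$ and all $\xi_w$ are positive.

\emph{Step 2. The T-system is periodic.} By \eqref{eq:lead}, the tuple $(\nu(x))_{x\in\Sigma_s}$ determines the tuples for $s+1$ and $s-1$, by rules independent of $s$. By Step 1 only finitely many tuples occur. Hence there is $\Omega>0$ with
\[
\nu(a,k+\Omega)=\nu(a,k)=e_{(a,k)}\qquad\text{for all }(a,k)\in\Sigma_0 .
\]
Thus the monomial $T_{(a,k)}$ occurs in $T_{(a,k+\Omega)}$. By (C2), the difference $T_{(a,k+\Omega)}-T_{(a,k)}$ has nonnegative coefficients. It vanishes at $q$ by \eqref{eq:value}, so it is zero. Therefore $\Omega$ is a period, and Theorem \ref{thm:A}(1) is proved.

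\subsection{Minimal period}

Let $\Phi$ be the map $(\log T_x)_{x\in\Sigma_0}\mapsto(\log T_x)_{x\in\Sigma_1}$ on positive solutions, viewed as a self-map of $\R^{\Sigma_0}$. It is real analytic, and its order $\Omega$ is the minimal period. A constant solution gives a fixed point $\xi$. Let $J$ be the derivative of $\Phi$ at $\xi$. Then $J^\Omega=1$.

We use Bochner's linearization. The map
\[
\Psi=\frac1\Omega\sum_{j=0}^{\Omega-1}J^{-j}(\Phi^j-\xi)
\]
has derivative $1$ at $\xi$ and satisfies $\Psi\circ\Phi=J\Psi$. So $J^k=1$ implies that $\Phi^k$ is the identity near $\xi$, and hence everywhere. Thus $J$ has order exactly $\Omega$. This order is the least common multiple of the orders of the eigenvalues of $J$.

An eigenvector of $J$ with eigenvalue $z$ is a nonzero solution $\zeta_az^u$ of the system \eqref{eq:T} linearized at $\xi$. For such a solution the linearized system reads
\[
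\zeta^\tr\bigl(A_+(z)F+A_-(z)(1-F)\bigr)=0 .
\]
So the eigenvalues of $J$ are the zeros of $\chi$, where we note that $\chi(0)=1$. This completes the proof of Theorem \ref{thm:A}.

\section{Perron--Frobenius method: reversible T-data}\label{sec:PF}

In this section we prove Theorem \ref{thm:B}. The necessity of \eqref{eq:rho} was shown in Section \ref{sec:newton}. The rest of the proof is independent of that section. Throughout, $\alpha$ is reversible and irreducible, and $P=\max_ap_a$.

\subsection{Orbits of $g$-vectors}

Let $\e$ be a sign. An \emph{$\e$-orbit} is a sequence $\gamma=(\gamma^s)_{s\in\Z}$ with $\gamma^s\in\R^{\Sigma_s}$ such that
\begin{equation}\label{eq:orbit}
\begin{split}
\gamma^{s+1}_{x^+}&=-\gamma^s_x,\\
\gamma^{s+1}_w&=\gamma^s_w+\sum_x\bigl(n^\e(w,x)[\gamma^s_x]_+-n^{-\e}(w,x)[-\gamma^s_x]_+\bigr).
\end{split}
\end{equation}
Here $x$ runs over the labels of time $s$, and $w\in\Sigma_s\cap\Sigma_{s+1}$. An orbit is determined by any one of its terms. The negative of an $\e$-orbit is a $(-\e)$-orbit.

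Let $g^\e_x$ be the $\e$-orbit with $(g^\e_x)^s=e_x$ for one, and hence for all, $s$ with $x\in\Sigma_s$. By (C1) and (C3)(i), $(g_x^\e)^s$ is the $g$-vector of $T_x$ with respect to the cluster of $\mathcal S_s$ and the matrix $\e B^s$. We record three consequences.
\begin{itemize}
\item[(a)] An identity among the $g^\pm_x$ remains true when all times are shifted by the same amount.
\item[(b)] For fixed $s$, a nonnegative linear combination of the $g^\e_x$ with $x\in\Sigma_s$ is an $\e$-orbit. This follows from the sign-coherence in (C3)(ii).
\item[(c)] If $x$ has time $s$, then \eqref{eq:orbit} gives
\[
(g^+_x+g^+_{x^+})^s=\sum_wn^-(w,x)e_w,\qquad (g^+_x+g^+_{x^+})^{s+1}=\sum_wn^+(w,x)e_w .
\]
\end{itemize}

\begin{lem}\label{lem:face}
Let $G$ be as in (C3)(ii). Suppose that $c\ge0$ and $Gc\le0$. Then there is a bijection $i\mapsto i'$ from the support of $c$ to the support of $Gc$ such that $Ge_i=-e_{i'}$.
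\end{lem}

\begin{proof}
Let $U$ and $V$ be the supports of $c$ and $Gc$. By sign-coherence, a row of $G$ indexed outside $V$ vanishes on $U$, and a row indexed in $V$ is nonpositive. Similarly, from $c=G^{-1}(Gc)$, a row of $G^{-1}$ indexed outside $U$ vanishes on $V$, and a row indexed in $U$ is nonpositive. So $-G$ restricts to an isomorphism $\Z^U\to\Z^V$ which is nonnegative and has a nonnegative inverse. Such a map is a permutation matrix.
\end{proof}

Two orbits \emph{clash} if some coordinate of some term is positive for one and negative for the other.

\begin{lem}\label{lem:label}
(1) The number $p_a$ is the least $j>0$ for which $g^\e_{(a,u)}$ and $g^\e_{(a,u+j)}$ clash. In particular, if $g^\e_{(a,u)}$ equals $g^\e_{(a',u')}$ or $-g^{-\e}_{(a',u')}$, then $p_a=p_{a'}$.

(2) If $g^\e_{(a,u)}=g^\e_{(a',u+j)}$ with $|j|<2p_a$, then $a'=a$ and $j=0$.
\end{lem}

\begin{proof}
(1) Orbits with labels in a common $\Sigma_s$ do not clash, by (C3)(ii). This covers $0<j<p_a$. For $j=p_a$, the coordinates at $(a,u)$ in the $u$th terms are $1$ and $-1$. The last claim follows from (a).

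(2) Put $p=p_a=p_{a'}$. By symmetry we may assume $j\ge0$. If $j<p$, both labels lie in $\Sigma_u$, and the $u$th terms are their unit vectors. So the labels agree.

If $p\le j<2p$, then $g^\e_{(a,u-p)}=g^\e_{(a',u+j-p)}$, and the label $(a',u+j-p)$ lies in $\Sigma_u$. So $g^\e_{(a,u-p)}$ does not clash with $g^\e_{(a,u)}$. This contradicts (1).
\end{proof}

\subsection{Propagation}

Fix $\eta\in\Z$. We say that $b\in I$ is \emph{matched} with $a\in I$ if $g^+_{(b,u)}=-g^-_{(a,u+\eta)}$ for one, and hence for all, $u$.

\begin{prop}\label{prop:prop}
If one element of $I$ is matched, then there is a permutation $\omega_+$ of $I$ such that every $b$ is matched with $\omega_+(b)$. Moreover $p_{\omega_+(b)}=p_b$.
\end{prop}

\begin{proof}
Let $b$ be matched with $a$, and let $n^\e_{cb;k}>0$ for some $\e$, $c$, $k$. We show that $c$ is matched.

Put $x=(b,0)$ and $y=(a,\eta)$. Since $p_a=p_b$ by Lemma \ref{lem:label}, we have
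\[
g^+_x+g^+_{x^+}=-(g^-_y+g^-_{y^+})
\]
term by term. Take the $s$th term, with $s=0$ if $\e=-$ and $s=1$ if $\e=+$. Apply (c) on the left and (C3)(iii) on the right. For some sign $\e'$, the $s$th terms of the two sides of
\begin{equation}\label{eq:mono}
\sum_wn^\e(w,x)\,g^+_w=-\sum_{w'}n^{\e'}(w',y)\,g^-_{w'}
\end{equation}
then agree. Both sides are $+$-orbits by (b), so \eqref{eq:mono} holds in all terms.

The $\eta$th term of the right hand side is $-\sum_{w'}n^{\e'}(w',y)e_{w'}\le0$. So Lemma \ref{lem:face} gives a bijection $w\mapsto w'$ from $U=\{w\mid n^\e(w,x)>0\}$ to $V=\{w'\mid n^{\e'}(w',y)>0\}$ with $g^+_w=-g^-_{w'}$.

Let $(c,k)\in U$ correspond to $(c',\eta+k+\delta)\in V$. It remains to prove that $\delta=0$. Put $p=p_c=p_{c'}$ and
\[
K=\{j\mid(c,j)\in U\},\qquad K'=\{j\mid(c',\eta+j)\in V\}.
\]
Both sets lie in $\{1,\dots,p-1\}$, so $|\delta|<p$.

Let $j\in K$, and let $(c,j)$ correspond to $(c'',\eta+j')\in V$. Then $p_{c''}=p$, so $0<j'<p$. By (a),
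\[
g^-_{(c',\eta+j+\delta)}=-g^+_{(c,j)}=g^-_{(c'',\eta+j')},\qquad|j+\delta-j'|<2p .
\]
By Lemma \ref{lem:label}(2) the two labels coincide, so $j+\delta\in K'$. The same argument for the inverse bijection gives $K'-\delta\subset K$. Hence $K'=K+\delta$. By reversibility, both $K$ and $K'$ are symmetric about $p/2$. Therefore $\delta=0$, and $c$ is matched with $c'$.

By irreducibility, every element of $I$ is matched. By Lemma \ref{lem:label}, the matching is a bijection which preserves the numbers $p_b$.
\end{proof}

\subsection{The sine wave}

\begin{prop}\label{prop:sine}
Suppose that $A_\e(e^{i\theta})\mu=0$ for some $0<\theta\le\pi/P$ and some nonzero real vector $\mu\ge0$. Then $h=\pi/\theta$ is an integer, and there is a permutation $\omega_\e$ of $I$, preserving the $p_a$, such that
\begin{equation}\label{eq:red}
g^\e_{(b,u)}=-g^{-\e}_{(\omega_\e(b),u+h)}\qquad\text{for all }b,u .
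\end{equation}
For each $\e$ there is at most one such $\theta$.
\end{prop}

\begin{proof}
We may assume $\e=+$, since interchanging $A_+$ and $A_-$ gives a T-datum.

\emph{Step 1. A linear solution.} Put $f(u)=\sin(\theta(u+\frac12))$ and $y_{(a,u)}=\mu_af(u)$. The hypothesis gives $y_w+y_{w^-}=\sum_xn^+(w,x)y_x$. For $w\in\Sigma_s$ we may therefore define
\begin{equation}\label{eq:gamma}
\gamma^s_w=y_w-\sum_{x:\ \text{time}\,\ge s}n^+(w,x)y_x=-y_{w^-}+\sum_{x:\ \text{time}\,<s}n^+(w,x)y_x .
\end{equation}
For $x$ of time $s$ we have $\gamma^s_x=y_x$ and $\gamma^{s+1}_{x^+}=-y_x$. Hence $\gamma^s$ and $\gamma^{s+1}$ are related by \eqref{eq:orbit} whenever $f(s)\ge0$.

\emph{Step 2. Signs.} Let $w=(a,u)\in\Sigma_s$ and $p=p_a$. We claim that $f(u)\ge0\ge f(u-p)$ implies $\gamma^s_w\ge0$, and that the opposite inequalities imply $\gamma^s_w\le0$.

Multiply row $a$ of $A_+(e^{i\theta})\mu=0$ by $e^{-ip\theta}$ and take imaginary parts. We get
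\begin{equation}\label{eq:im}
\sum_{b,k}n^+_{ab;k}\,\mu_b\sin((p-k)\theta)=\mu_a\sin(p\theta).
\end{equation}
For $0<k<p$, both $\sin(k\theta)$ and $\sin((p-k)\theta)$ are positive. If $p\theta=\pi$, then all $n^+_{ab;k}\mu_b$ vanish. So $\gamma^s_w=\mu_af(u)$, and the claim follows.

Let $p\theta<\pi$ and $f(u)\ge0\ge f(u-p)$. Then
\[
f(u-k)=\frac{\sin((p-k)\theta)f(u)+\sin(k\theta)f(u-p)}{\sin(p\theta)}\le\frac{\sin((p-k)\theta)}{\sin(p\theta)}f(u).
\]
The upper bound is nonnegative. So by \eqref{eq:im} the first sum in \eqref{eq:gamma} is at most $\mu_af(u)=y_w$, and $\gamma^s_w\ge0$. The opposite case follows on replacing $f$ by $-f$.

\emph{Step 3. One matched element.} Let $H$ be the least integer with $H+\frac12>h$. Since $h\ge P$, we have $H\ge P$, $f(H)<0$, and
\[
f(u)\ge0\quad(0\le u<H),\qquad f(u)\le0\quad(-P\le u<0\ \text{ or }\ H\le u<H+P).
\]
By Step 2, $\gamma^0\ge0$ and $\gamma^H\le0$. By Step 1 and (b),
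\begin{equation}\label{eq:lin}
\gamma^s=\sum_{x\in\Sigma_0}\gamma^0_x\,(g^+_x)^s\qquad(0\le s\le H).
\end{equation}
Choose $a$ with $\mu_a>0$, so that $\gamma^H_{(a,H)}<0$. Lemma \ref{lem:face} gives $(b,k)\in\Sigma_0$ with $(g^+_{(b,k)})^H=-e_{(a,H)}$. So $b$ is matched with $a$ for $\eta=H-k$, and $1\le\eta\le H$. Proposition \ref{prop:prop} now gives \eqref{eq:red} with $\eta$ in place of $h$.

\emph{Step 4. We have $\eta=h$.} By Step 3 and \eqref{eq:lin},
\[
\gamma^\eta_{(\omega_+(b),\eta+k)}=-\gamma^0_{(b,k)}\qquad\text{for all }(b,k)\in\Sigma_0 .
\]
Take $k=0$ and $k=p_b-1$, and sum each identity over $b$. We obtain
\[
f(\eta)=-f(0)=-\sin\tfrac\theta2,\qquad f(\eta-1)=-f(-1)=\sin\tfrac\theta2 .
\]
On the other hand $f(\eta-1)-f(\eta)=-2\cos(\eta\theta)\sin\frac\theta2$. So $\cos(\eta\theta)=-1$. Since $0<\eta\le h+\frac12<3h$, we conclude that $\eta=h$.

Finally, for $0\le s<h$ the vector $\gamma^s$ has the positive entry $\mu_af(s)$. By \eqref{eq:lin}, $h$ is thus the least $s>0$ such that $(g^+_x)^s\le0$ for all $x\in\Sigma_0$. This description does not involve $\theta$, so $\theta$ is unique.
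\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Assume \eqref{eq:rho}. By reversibility, the matrix $C_\e(\theta)=\diag(e^{-ip_a\theta/2})A_\e(e^{i\theta})$ is real:
\[
C_\e(\theta)_{ab}=2\delta_{ab}\cos\frac{p_a\theta}2-\sum_kn^\e_{ab;k}\cos\Bigl(\bigl(k-\frac{p_a}2\bigr)\theta\Bigr).
\]
For $0\le\theta\le\pi/P$, the matrix $2-C_\e(\theta)$ is nonnegative. At $\theta=0$ it equals $N_\e(1)$, which has spectral radius less than $2$. At $\theta=\pi/P$ it has a diagonal entry at least $2$.

Let $\theta_\e\in(0,\pi/P]$ be the first value at which its spectral radius is $2$. Then $\theta_\e$ is the smallest positive zero of $\det A_\e(e^{i\theta})$, and $C_\e(\theta_\e)$ has a nonzero null vector $\mu\ge0$. By Proposition \ref{prop:sine}, $h_\e$ is an integer and \eqref{eq:red} holds for both signs. This proves (3).

Put $L=h_++h_-$ and $\omega=\omega_-\omega_+$. Applying \eqref{eq:red} twice gives $g^+_{(a,u)}=g^+_{(\omega(a),u+L)}$. By (C4),
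\begin{equation}\label{eq:half}
T_{(a,u)}=T_{(\omega(a),u+L)} .
\end{equation}
Apply this identity to the reversed solution $T_{(a,p_a-u)}$. Since $p_{\omega(a)}=p_a$, we get $T_{(a,u+L)}=T_{(\omega(a),u)}$, which is (1). Together with \eqref{eq:half} it gives (2).

Applying (1) twice and comparing with (2), we find $T_{(\omega^2(a),0)}=T_{(a,0)}$. Hence $\omega^2=\mathrm{id}$. The statement for the Y-system follows from (C4). \qed

\section{Restricted T-systems and further examples}\label{sec:ex}

By Proposition \ref{prop:sine}, one nonzero nonnegative null vector of $C_\e(\theta)$ with $0<\theta\le\pi/P$ for each sign is enough. Such a pair of vectors gives \eqref{eq:red}, hence periodicity, and the two angles are then $\theta_\pm$.

\subsection{Restricted T-systems}

We check that Theorem \ref{thm:B} gives the known half-period \cite{IIKNS,IIKKN}. We use the enumeration of nodes and the numbers $t$, $t_a$ of \cite[\S2]{IIKNS}. The level $\ell\geq2$ system of type $X_r$ has the form
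\[
T^{(a)}_m(u-\tfrac1{t_a})\,T^{(a)}_m(u+\tfrac1{t_a})=T^{(a)}_{m-1}(u)\,T^{(a)}_{m+1}(u)+M^{(a)}_m(u)\qquad(0<m<t_a\ell).
\]
Let $I$ be the set of these pairs $(a,m)$, and put
\[
p_{(a,m)}=2t/t_a,\qquad T_{((a,m),u)}=T^{(a)}_m(u/t-1/t_a).
\]
Let $N_+$ record the first monomial and $N_-$ the second. This is a T-datum with $D=1$ \cite[\S4]{M1}. It is irreducible and reversible.

The vector $\mu_{(a,m)}=\sin(\pi m/t_a\ell)$ is a null vector of $C_+(\pi/t\ell)$. So $h_+=t\ell$.

The monomial $M^{(b)}_{t_b}$ involves only variables $T^{(a)}_{t_a}$. Hence we may look for a null vector of $C_-$ supported on the indices $(a,t_a)$, with entries $\mu_a$. Put $\psi=\pi/h^\vee$ and $\theta=\psi/t$. Substitution shows that the following vectors work.
\[
\begin{array}{c|c|l}
X_r&h^\vee&\mu\\ \hline
A,D,E&h&\text{the Perron--Frobenius vector of the Dynkin diagram}\\
B_r&2r-1&\mu_a=\sin a\psi\ \ (a<r),\quad\mu_r=\sin r\psi\,/\,(2\cos\frac\psi2)\\
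C_r&r+1&\mu_a=\sin(a\psi/2)\\
F_4&9&\bigl(\sin\psi,\ \sin2\psi,\ \sin3\psi\,/\,(2\cos\frac\psi2),\ \sin3\psi-\sin2\psi\bigr)\\
G_2&4&\bigl(2\cos\frac\psi3,\ 1\bigr)
\end{array}
\]
So $h_-=th^\vee$. In the original time variable the half-period is $(h_++h_-)/t=h^\vee+\ell$. The explicit form of $\omega$ for these systems is given in \cite{IIKNS,IIKKN}.

\subsection{Further examples}

\begin{exmp}
The third datum in \cite[Table 1]{M2} is
\[
A_+=\begin{pmatrix}1+z^2&-z\\-z-z^5-z^9&1+z^{10}\end{pmatrix},\qquad
A_-=\begin{pmatrix}1+z^2&0\\-z^3-z^7&1+z^{10}\end{pmatrix}.
\]
Here $\det C_+=2\cos6\theta-1$ and $\det C_-=4\cos\theta\cos5\theta$. So $h_+=18$ and $h_-=10$. These are the lengths found in \cite{M2} by carrying out the mutations.
\end{exmp}

\begin{exmp}
We give a family in which the level direction of the $B_2$ system is replaced by other diagrams. Fix $k\ge1$. Let $\Gamma$ be the adjacency matrix of the path $1,\dots,k$ with a loop at $k$. Let $\Gamma'$ be that of $D_{2k+2}$, with long arm $1,\dots,2k$ and branch node $2k$.

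Define $E\colon\R^k\to\R^{2k+2}$ by $Ee_j=e_{2j}$. Then
\[
(\Gamma'^2-2)E=E\Gamma,\qquad E^\tr E=1,\qquad E^\tr\Gamma'E=0 .
\]
Put $D=1$ and
\begin{align*}
A_+&=\begin{pmatrix}1+z^4-z^2\Gamma&0\\0&1+z^2-z\Gamma'\end{pmatrix},\\
A_-&=\begin{pmatrix}1+z^4&-(z+z^3)E^\tr-z^2E^\tr\Gamma'\\-zE&1+z^2\end{pmatrix}.
\end{align*}
The first identity shows that $C_+C_-^\tr$ is symmetric, which is \eqref{eq:symp}. The datum is reversible and irreducible.

The Perron--Frobenius vector of $\Gamma'$, extended by zero, is a null vector of $C_+(\pi/(4k+2))$. The vector $(\sqrt3\,e_1,Ee_1)$ is a null vector of $C_-(\pi/6)$. Hence $h_+=4k+2$ and $h_-=6$, and the system has the half-period $4k+8$.
\end{exmp}

\section{Remark on nonreversible T-data}\label{sec:open}

Theorem \ref{thm:A} decides periodicity for every T-datum with diagonal $N_0$. For data which are not reversible, two refinements remain unproved.

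First, we do not know whether \eqref{eq:rho} alone implies periodicity for such data. The proof in Section \ref{sec:newton} does use less than Theorem \ref{thm:A} assumes. It needs only \eqref{eq:rho} and the absence of positive zeros for \emph{one} of the two determinants. So a counterexample would have to satisfy \eqref{eq:rho} while both determinants have positive zeros.

Second, we do not prove an analogue of \eqref{eq:red} for such data. Reversibility was used to obtain a real nonnegative null vector on the unit circle, and to show that all elements of $I$ are matched with the same shift of time.

\end{document}
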